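\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\g}{\gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Bartnik stationary extension conjecture}
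\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bartnik conjectured that a bounded domain in a horizon-free, asymptotically flat initial data set has a stationary vacuum extension with the same boundary data. We prove that existence fails, in every dimension $n\geq 3$, for an open set of boundary data of positive curvature and positive mean curvature. The obstruction is local at the boundary. It appears whenever initial data approach the formation of an apparent horizon with non-zero shear or matter flux.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Bartnik's quasi-local mass in its space-time form. Let $(M,g,k)$ be an initial data set of dimension $n\geq 3$, with scalar curvature $s_g$ and energy and momentum densities
$$\mu=\tfrac12\big(s_g-|k|^2+(\tr k)^2\big),\qquad J=\dv k-d\tr k.$$
The dominant energy condition is $\mu\geq|J|$. A closed hypersurface $\Si\subset M$ with outward unit normal $\nu$ carries the Bartnik data
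\be\label{data}
(\g,H,P,\om).
\ee
Here $\g$ is the induced metric, $H$ is the mean curvature, $P=\tr_\g k$ and $\om=k(\nu,\cdot)|_{T\Si}$. The null expansions are $\theta_\pm=H\pm P$, and $\Si$ is called a horizon if one of them vanishes identically.

We call a compact domain $\Omega$ \emph{admissible} if it lies in a complete, asymptotically flat (AF) initial data set which satisfies the dominant energy condition and has no horizons. An \emph{extension} of $\Omega$ is an AF initial data set whose inner boundary has the same data \eqref{data} as $\partial\Omega$. The Bartnik mass \cite{B1}, \cite{B3} is
\be\label{mass}
m_B(\Omega)=\inf\, m_{ADM}(M,g,k),
\ee
taken over the extensions which satisfy the dominant energy condition and a no-horizon condition. Here $m_{ADM}=\sqrt{E^2-|p|^2}$, where $(E,p)$ is the ADM energy-momentum. See \cite{Mc} for the variants of this definition.

An extension is \emph{stationary vacuum} if its interior embeds as a space-like hypersurface in a Ricci-flat space-time with a time-like Killing field. Bartnik proposed the following, cf.~\cite{B1}, \cite{B3}, \cite[\S 4]{B4}.

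\medskip
{\bf Conjecture I (Stationary Minimization Conjecture).} For an admissible domain $\Omega$, the infimum \eqref{mass} is attained by a stationary vacuum extension.
\medskip

This contains an existence statement for a non-linear boundary value problem.

\medskip
{\bf Conjecture II (Stationary Extension Conjecture).} Every admissible domain has a stationary vacuum extension.
\medskip

Conjecture II is often posed for arbitrary data on $S^2$, and with uniqueness included, cf.~\cite{E}. We have stated a weaker form, since our aim is to disprove it.

An \cite{An1} proved that the data \eqref{data} are elliptic for the stationary vacuum equations, and solved the problem near the round sphere in Minkowski space. Ellithy \cite{E} solved it near each coordinate sphere in the Schwarzschild exterior. After work of An \cite{An2} and Huang--Lee \cite{HL}, Hirsch--Huang \cite{HH} proved that a minimizer of positive mass, if there is one, is stationary vacuum. The general existence question, recorded as open in \cite{CRS} and still posed in \cite{E}, is left undecided by these results.

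More is known for the time-symmetric problem, where $k=0$ and the extension is required to be static. Anderson--Jauregui \cite{AJ} found locally flat domains which have no minimizer. The work closest to ours is that of Anderson \cite{A}, who showed that $(\g,H)$ has no static vacuum extension if the Gauss curvature of $\g$ is a Morse function and $H>0$ is small. His idea is that the rigidity of static solutions with minimal boundary is stable, so that it rules out a whole open set of nearby data. This does not exclude stationary extensions, even of time-symmetric data. The Killing field may have twist, and it may be tilted against the boundary by an uncontrolled amount.

We apply the same idea to a different rigidity statement, and obtain the following.

\begin{theorem}\label{main}
For each $n\geq3$ there is a non-empty $C^\infty$-open set of data $(\g,H,P,\om)$ on $S^{n-1}$ with these properties.
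\begin{itemize}
\item[(i)] The metric $\g$ has positive curvature, $H>0$, and the data are those of the boundary of an admissible ball.
\item[(ii)] The data have no stationary vacuum extension.
\item[(iii)] If a Ricci-flat space-time contains a space-like sphere $\Si$ with these data, then no Killing field defined near $\Si$ has time-like normal component at every point of $\Si$.
\end{itemize}
\end{theorem}

Thus Conjectures I and II are false. By (iii), existence still fails if one allows ergoregions, as long as the Killing flow of the boundary sweeps out a time-like hypersurface. The topology and the asymptotics of the extension play no role. The exact non-existence criterion is Theorem \ref{obstruction}. It applies for instance to the data
\be\label{explicit}
\g=\g_{+1},\qquad H=\e(2+\cos\vt),\qquad P=-\tfrac74\e,\qquad \om=0
\ee
on the unit sphere $(S^2,\g_{+1})$, where $\vt$ is the polar angle and $\e>0$ is small.

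Neither matter nor momentum is needed to produce a counterexample.

\begin{theorem}\label{vacuum}
There is a complete, scalar-flat AF metric on $\bR^3$ without compact minimal surfaces, containing a ball whose boundary data $(\g,H,0,0)$ have no stationary vacuum extension.
\end{theorem}

In all of our examples $\theta_+$ is negative on part of the boundary; this part can be an arbitrarily small cap, cf.~Remark \ref{cap}. Bartnik's conjectures allow this, since the ambient data contain no horizon. We do not settle the narrower question in which $H>|P|$ is required at every point.

\medskip

The rigidity statement we use is that a strictly stable surface with $\theta_\pm=0$, along which a non-trivial Killing field is future causal, is the bifurcation surface of a Killing horizon and has constant surface gravity. In substance this is known, cf.~\cite{BCH}, \cite{MS}, \cite{AMS}, \cite{CM}. The new point is an estimate showing that it is stable, with constants depending only on the Bartnik data. Whereas stability is obtained in \cite{A} from a compactness theorem for exterior solutions, here it comes from the constraint equations on the boundary alone. When the expansions are small, the estimate bounds one null component of the Killing field from above, to leading order, by the solution of a linear equation with source $\theta_+$. If that solution changes sign, the Killing field cannot be causal.

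\medskip

The paper is arranged as follows. In \S 2 we state the boundary constraints and prove the stability estimate. In \S 3 we derive the non-existence criterion and show that it is met at the threshold of horizon formation. Two families of examples are constructed in \S 4, which proves Theorems \ref{main} and \ref{vacuum}. The constraints are derived in the Appendix, \S 5.

\section{Boundary Behavior}

Let $\Si$ be a closed connected manifold of dimension $n-1\geq2$. Let $\cB$ be the space of smooth data \eqref{data} on $\Si$, with the $C^2$ topology on $\g$ and the $C^1$ topology on $H,P,\om$.

Suppose $\Si$ is a space-like submanifold of codimension two in a connected Ricci-flat space-time, with connection $\nabla$. Let $(e_0,\nu)$ be an orthonormal frame of its normal bundle, with $e_0$ future-directed. When $\Si$ lies in an initial data set, $e_0$ is the normal to the slice and $k=\nabla e_0$. Put $\ell_\pm=\nu\pm e_0$, so that $\la\ell_+,\ell_-\ra=2$. For $Y,Z$ tangent to $\Si$, set
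$$\chi_\pm(Y,Z)=\la\nabla_Y\ell_\pm,Z\ra,\qquad \theta_\pm=\tr_\g\chi_\pm,\qquad \om(Y)=\la\nabla_Ye_0,\nu\ra.$$
This agrees with the notation of \S 1. The Bartnik data give no control on the trace-free parts of $\chi_\pm$.

Given a Killing field $T$, write along $\Si$
\be\label{T}
T=a\,\ell_+-b\,\ell_-+X,\qquad \ka=\tfrac12\la\nabla_{\ell_+}T,\ell_-\ra,
\ee
with $X$ tangent to $\Si$. Then $\la T,T\ra=|X|^2-4ab$. We say that $T$ is \emph{normally causal} on $\Si$ if $a,b\geq0$, and \emph{causal} on $\Si$ if in addition $|X|^2\leq4ab$. Up to sign, a time-like Killing field is causal, and one with time-like normal component is normally causal. On the standard slice of a static metric with potential $u$, one has $a=b=u/2$, $X=0$ and $\ka=\nu(u)$.

Consider the operators on $(\Si,\g)$ given by
\be\label{L}
L_\pm f=-\Delta f\pm2\la\om,df\ra+\big(\tfrac12s_\g\pm\dv\om-|\om|^2\big)f.
\ee
They depend only on $(\g,\om)$, and each is the formal adjoint of the other.

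\begin{lemma}\label{constraints}
For any Killing field $T$, the following equations hold on $\Si$:
\begin{align}
\tfrac12\cL_X\g&=b\chi_--a\chi_+,\label{E0}\\
2L_+b+a|\chi_+|^2&=(\ka-\om(X))\theta_++X(\theta_+)+b\,\theta_+\theta_-,\label{E1}\\
2L_-a+b|\chi_-|^2&=(\ka-\om(X))\theta_--X(\theta_-)+a\,\theta_+\theta_-,\label{E2}\\
d\ka&=\dv(a\chi_++b\chi_-)-a(d\theta_+-\theta_+\om)-b(d\theta_-+\theta_-\om)-\iota_Xd\om.\label{E3}
\end{align}
\end{lemma}

The proof is given in the Appendix. In the static case, \eqref{E1}--\eqref{E3} reduce to the Hamiltonian and momentum constraints of \cite[\S 5]{A}.

We recall some standard facts about an operator $L=-\Delta+(\text{lower order terms})$ with smooth real coefficients on $\Si$, cf.~\cite[\S 4]{AMS}. It has a real principal eigenvalue $\lambda$, whose eigenspace is spanned by a positive function. The adjoint has the same principal eigenvalue. If $\lambda>0$, then $L$ is invertible, and $Lf>0$ implies $f>0$.

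We call $(\g,\om)$ \emph{strictly stable} if the principal eigenvalue $\lambda$ of $L_\pm$ is positive, and we write $\psi_\pm>0$ for the principal eigenfunctions. For example, $(\g,0)$ is strictly stable if $s_\g>0$.

\begin{proposition}\label{rigid}
Suppose that $(\g,\om)$ is strictly stable, $\theta_\pm=0$, and $T$ is causal on $\Si$. Then $T=0$ on $\Si$ and $\ka$ is constant.
\end{proposition}

\begin{proof}
Integrating \eqref{E1} against $\psi_-$ gives $\int\psi_-(2\lambda b+a|\chi_+|^2)=0$, so $b=0$. Likewise $a=0$, and hence $X=0$. Now \eqref{E3} gives $d\ka=0$.
\end{proof}

The next result is the stable form of Proposition \ref{rigid}. We write $\|\cdot\|$ for the $L^2$ norm on $(\Si,\g)$, and $\bar\ka$ for the mean value of $\ka$.

\begin{proposition}\label{stable}
Let $(\g_0,\om_0)$ be strictly stable. There are a $C^2\times C^1$ neighborhood $\mathcal V$ of $(\g_0,\om_0)$ and constants $\eta_0,C>0$ with the following property. Suppose that $(\g,\om)\in\mathcal V$, that $\|\theta_\pm\|_{C^1}\leq\eta\leq\eta_0$, and that $T$ is causal on $\Si$. Then
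\be\label{est}
\|a\|_{H^1}+\|b\|_{H^1}+\|X\|+\|\ka-\bar\ka\|\leq C\eta\,|\bar\ka|.
\ee
If $\g_0$ has no non-zero Killing fields, it suffices that $T$ be normally causal.
\end{proposition}

\begin{proof}
Constants below depend only on $(\g_0,\om_0)$, and we take $\eta_0\leq1$.

The operators $L_\pm$ are not symmetric, but they are coercive after a change of weight. To see this, work first at $(\g_0,\om_0)$, with eigenfunctions $\psi_\pm$. For $f=\psi_+y$, the product rule gives
$$2y\,L_+f=L_+(\psi_+y^2)+\lambda\psi_+y^2+2\psi_+|dy|^2.$$
Multiply by $\psi_-$ and integrate. With $\varrho=\psi_-/\psi_+$, the result is
$$\int\varrho f\,L_+f=\int\psi_+\psi_-\big(\lambda y^2+|dy|^2\big).$$
The same computation applies to $L_-$, with weight $\varrho^{-1}$. The bilinear forms $\int f_1L_\pm f_2$ on $H^1\times H^1$ are bounded, and depend continuously in norm on $(\g,\om)\in C^2\times C^1$. Keeping $\varrho$ fixed and taking $\mathcal V$ small, we therefore have $c>0$ such that
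\be\label{coer}
\int\varrho^{\pm1}f\,L_\pm f\geq c\,\|f\|_{H^1}^2\qquad\text{for all }(\g,\om)\in\mathcal V.
\ee

Put $Q=\|a\|+\|b\|+\|X\|+\|\ka\|$, and let $G_+$ and $G_-$ be the right sides of \eqref{E1} and \eqref{E2}. Then $\|G_\pm\|\leq C\eta Q$. Multiply \eqref{E1} by $\varrho b$ and \eqref{E2} by $\varrho^{-1}a$, and integrate. Since $ab\geq0$, the terms containing $\chi_\pm$ may be dropped, and \eqref{coer} gives
\be\label{ab}
\|a\|_{H^1}+\|b\|_{H^1}\leq C\eta Q.
\ee

We now use the same two equations with the multipliers interchanged. Multiplying \eqref{E1} by $a$ gives
$$\|a\chi_+\|^2=\int aG_+-2\int aL_+b\leq\|a\|\,\|G_+\|+C\|a\|_{H^1}\|b\|_{H^1}\leq C\eta^2Q^2.$$
Multiplying \eqref{E2} by $b$ bounds $b\chi_-$ in the same way. Thus
\be\label{shear}
\|a\chi_+\|+\|b\chi_-\|\leq C\eta Q.
\ee
These are the only combinations in which $\chi_\pm$ enter \eqref{E0} and \eqref{E3}.

Next we claim that
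\be\label{X}
\|X\|\leq C\eta Q.
\ee
If $T$ is causal, then $|X|\leq a+b$, and \eqref{X} follows from \eqref{ab}. If $\g_0$ has no Killing fields, then Korn's inequality reads $\|X\|_{H^1}\leq C\|\cL_X\g_0\|$. It persists for $\g$ close to $\g_0$, because $\|\cL_X(\g-\g_0)\|\leq C\|\g-\g_0\|_{C^1}\|X\|_{H^1}$. In this case \eqref{X} follows from \eqref{E0} and \eqref{shear}.

To estimate $\ka$ we argue by duality, as in the almost-Schur lemma of De Lellis--Topping \cite{DT}. Let $f$ be the solution of $\Delta f=\ka-\bar\ka$ with mean zero. Then $\|f\|_{H^2}\leq C\|\ka-\bar\ka\|$, uniformly on $\mathcal V$. Pairing \eqref{E3} with $df$ and integrating by parts gives
$$\|\ka-\bar\ka\|^2=-\int\la d\ka,df\ra\leq\int\la a\chi_++b\chi_-,D^2f\ra+C\big(\|a\|+\|b\|+\|X\|\big)\|df\|.$$
By \eqref{ab}--\eqref{X}, it follows that $\|\ka-\bar\ka\|\leq C\eta Q$.

The left side of \eqref{est} is therefore at most $C\eta Q$. In particular $Q\leq C|\bar\ka|+C\eta Q$. For $\eta_0$ small this gives $Q\leq C|\bar\ka|$, and \eqref{est} follows.
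\end{proof}

\section{Behavior near Horizons}

Consider the data in $\cB$ with the following property: in any connected Ricci-flat space-time containing $\Si$ with these data, every Killing field which is causal on $\Si$ vanishes identically. Let $\cO\subset\cB$ be the interior of this set of data. Define $\cO'\subset\cO$ in the same way, with ``normally causal'' in place of ``causal''.

\begin{lemma}\label{noext}
Data in $\cO$ have no stationary vacuum extension $(M,g,k)$. This holds even if $(g,k)$ is only required to be smooth in the interior and $C^2\times C^1$ up to $\partial M$, with no condition on the Killing field at $\partial M$.
\end{lemma}

\begin{proof}
Take a collar $\Si\times[0,1)$ of $\partial M$. The data of $\Si\times\{t\}$ converge in $\cB$ to those of $\partial M$ as $t\to0$, so they lie in $\cO$ for small $t>0$. But the Killing field is time-like along $\Si\times\{t\}$.
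\end{proof}

We can now state the non-existence criterion.

\begin{theorem}\label{obstruction}
Let $(\g_0,\om_0)$ be strictly stable, with operators $L^0_\pm$, and let $C_0>0$. Let $h_0$ be a smooth function such that the solution $v$ of
\be\label{v}
L^0_+v=h_0
\ee
takes both positive and negative values. Then there is $\delta>0$ such that $\cO$ contains all data for which $\theta_+=\e h$ with $0<\e<\delta$, and
\be\label{nbhd}
\|\g-\g_0\|_{C^2}+\|\om-\om_0\|_{C^1}+\|h-h_0\|_{C^1}<\delta,\qquad \|\theta_-\|_{C^1}<C_0.
\ee
If $\g_0$ has no non-zero Killing fields, the same holds with $\cO'$ in place of $\cO$.
\end{theorem}

Note that $\theta_-$ is not required to be small, or to have a sign.

\begin{proof}
The conditions define an open subset of $\cB$. So it suffices to take a Killing field $T$ which is causal on $\Si$ (normally causal, for the last statement) and to show that $T\equiv0$.

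Since $v$ takes both signs, there are smooth positive functions $q_1,q_2$ with $\int q_1v\,dv_{\g_0}=-2$ and $\int q_2v\,dv_{\g_0}=2$. Let $\phi_i>0$ solve $L^0_-\phi_i=q_i$. By \eqref{v}, $\int\phi_ih_0\,dv_{\g_0}=\int q_iv\,dv_{\g_0}$. Hence, for $\delta$ small, all data satisfying \eqref{nbhd} have
\be\label{test}
L_-\phi_i>0,\qquad \int\phi_1h\leq-1,\qquad \int\phi_2h\geq1.
\ee

Next replace $\ell_\pm$ by $\e^{\mp1/2}\ell_\pm$. This constant boost of the normal frame leaves $\g,\om,X,\ka$ and the causality conditions unchanged. In the new frame,
$$\theta_+=\sqrt\e\,h,\qquad \|\theta_-\|_{C^1}<C_0\sqrt\e.$$
For $\delta$ small, Proposition \ref{stable} applies with $\eta=C\sqrt\e$. Here and below, $C$ depends only on $\g_0,\om_0,h_0$ and $C_0$. The right side $G_+$ of \eqref{E1} satisfies
$$G_+-\bar\ka\,\theta_+=(\ka-\bar\ka-\om(X))\theta_++X(\theta_+)+b\,\theta_+\theta_-,$$
so \eqref{est} gives $\|G_+-\sqrt\e\,\bar\ka h\|\leq C\e|\bar\ka|$. Integrate \eqref{E1} against $\phi_i$. Since $a,b\geq0$, we obtain from \eqref{test}
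\be\label{key}
0\leq\int\big(2b\,L_-\phi_i+\phi_i\,a|\chi_+|^2\big)\leq\sqrt\e\,\bar\ka\int\phi_ih+C\e|\bar\ka|.
\ee
Take $i=1$ if $\bar\ka\geq0$ and $i=2$ otherwise. Then \eqref{key} gives $0\leq(C\e-\sqrt\e)|\bar\ka|$, which forces $\bar\ka=0$ once $\delta<C^{-2}$.

By \eqref{est}, $a$, $b$, $X$ and $\ka$ all vanish. Thus $T=0$ on $\Si$, and so $\nabla_YT=0$ for $Y$ tangent to $\Si$. The only remaining component of the skew form $\nabla T$ is $\ka$, which is also zero. A Killing field which vanishes together with its first derivative at a point is identically zero.
\end{proof}

For the data \eqref{explicit} one has $L^0_+=-\Delta+1$ and $h_0=\frac14+\cos\vt$. Then $v=\frac14+\frac13\cos\vt$, which takes both signs.

\begin{remark}\label{sharp}
The hypothesis on $v$ cannot be weakened to a change of sign of $h_0$. Consider the time-symmetric Schwarzschild slice whose horizon is the unit $2$-sphere. The normal graph of $\e v$ over the horizon has $\g=\g_{+1}+O(\e^2)$ and $\theta_\pm=\e(-\Delta+1)v+O(\e^2)$. If $v>0$, this graph bounds a static vacuum extension. For $v=1+\frac12\cos\vt$, the function $h_0=1+\frac32\cos\vt$ nevertheless changes sign.

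If $v$ itself changes sign, the graph crosses the horizon, and the static Killing field reverses its time orientation along it. So some causality condition is needed in any local statement such as Theorem \ref{obstruction}.
\end{remark}

It remains to find such data on the boundary of an admissible domain. The graphs just described will not do, since their ambient slice contains a horizon. The way out is that the variation of $\theta_+$ within a slice is governed by an operator different from $L_+$.

Suppose $\Si\subset(M,g,k)$ has $\theta_+=0$. By the variation formula for the expansion \cite{AMS}, \cite{GS}, the normal graph $\exp(\e w\nu)$ of a smooth function $\e w$ has
\be\label{var}
\theta_+=\e\,(L_+-W)w+O(\e^2),\qquad W=\tfrac12|\chi_+|^2+\mu+J(\nu),
\ee
with the error estimate valid in every $C^m$ norm. The dominant energy condition gives $W\geq0$.

\begin{theorem}\label{threshold}
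Let $(g_j,k_j)$ be initial data on $\Si\times(-1,1)$ which satisfy the dominant energy condition and converge smoothly to $(g,k)$. Suppose that none of the $(g_j,k_j)$ contains a graph over $\Si$ with $\theta_+<0$ everywhere. Suppose also that in the limit, $\Si=\Si\times\{0\}$ has $\theta_+=0$ and $W\not\equiv0$.

Then there are graphs $\Si'$, arbitrarily $C^\infty$-close to $\Si$, whose Bartnik data with respect to $(g_j,k_j)$ lie in $\cO$ for all large $j$.
\end{theorem}

\begin{proof}
We work first in the limit $(g,k)$. Let $(\g_0,\om_0)$ be the data induced on $\Si$, and let $\sigma$ and $\psi>0$ be the principal eigenvalue and eigenfunction of $L^0_+-W$. If $\sigma\neq0$, then by \eqref{var} the graph of $-\e\sigma\psi$ has $\theta_+<0$ for small $\e>0$. The same would then be true in $(g_j,k_j)$ for large $j$, contrary to hypothesis. Hence $\sigma=0$.

Let $\phi>0$ span the kernel of the adjoint, so that $L^0_-\phi=W\phi$. Pairing this with the principal eigenfunction $\psi_+$ of $L^0_+$ gives
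$$\lambda\int\phi\,\psi_+=\int W\phi\,\psi_+>0.$$
Thus $(\g_0,\om_0)$ is strictly stable.

Choose a smooth function $v\not\equiv0$, supported in $\{W>0\}$, with $\int W\phi\,v=0$. Then $v$ takes both signs. The function $h_0=L^0_+v$ satisfies $\int\phi\,h_0=\int W\phi\,v=0$. By the Fredholm alternative, there is a smooth $w$ with $(L^0_+-W)w=h_0$.

On the graph of $\e w$, as $\e\to0$, we have $(\g,\om,\theta_+/\e)\to(\g_0,\om_0,h_0)$ smoothly, and $\theta_-$ stays bounded in $C^1$. By Theorem \ref{obstruction}, its data lie in $\cO$ for every small $\e>0$. Fix such a graph $\Si'$. Since $\cO$ is open, the data of $\Si'$ with respect to $(g_j,k_j)$ lie in $\cO$ for large $j$.
\end{proof}

We close this section with a consequence for the minimization problem itself.

\begin{corollary}\label{nomin}
Let $(M,g,k)$ be a smooth AF extension of data in $\cO$, satisfying the dominant energy condition and $E>|p|$. Then $(M,g,k)$ is not a local minimizer of the ADM mass among extensions of the same data which satisfy the dominant energy condition.
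\end{corollary}

\begin{proof}
Here ``local'' refers to the weighted $C^{2,\alpha}\times C^{1,\alpha}$ topology of \cite{HH}. By \cite[Theorem 7]{HH}, the interior of such a local minimizer with $E>|p|$ embeds in a vacuum space-time with a time-like Killing field. This contradicts Lemma \ref{noext}.
\end{proof}

Hence for the domains in Theorems \ref{main} and \ref{vacuum}, and for any no-horizon condition which is open in this topology, no extension of positive mass attains the infimum \eqref{mass}.

\section{Collar metrics}

The examples below are initial data on $\bR^n$ in which every coordinate sphere $\{r=const\}$ has
\be\label{fol}
H>|P|.
\ee
Such data have no horizons. Indeed, a closed embedded hypersurface touches a coordinate sphere from the inside at a maximum point of $r$. At that point it has the same $P$ as the sphere and at least the same $H$, so both expansions are positive there.

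Both families contain a long, almost cylindrical region, like the collars of Mantoulidis--Schoen \cite{MaS}. In the first family the boundary can be written down explicitly, so we apply Theorem \ref{obstruction} directly.

\begin{proof}[Proof of Theorem \ref{main}]
Put $d=n-1$. Fix a smooth non-decreasing function $m(r)$ which vanishes near $0$, is constant for large $r$, and satisfies $m(r)\leq r^{n-2}$, with equality on $[\frac12,2]$. Fix a cutoff function $0\leq\zeta\leq1$, supported in $(\frac12,2)$ and equal to $1$ near $r=1$. Let $\g_0$ be a metric on $S^d$ close to the round metric $\g_{+1}$, and set $\g_r=\g_{+1}+\zeta(r)(\g_0-\g_{+1})$. We take $\g_0$ so close to $\g_{+1}$ that each $\g_r$ has positive curvature and
\be\label{mc}
\frac dr+\frac12\tr_{\g_r}\partial_r\g_r>0.
\ee
Let $\beta=\frac78$. Fix a second cutoff function $0\leq\xi\leq1$, equal to $1$ near $r=1$ and supported in the interior of $\{\zeta=1\}\cap\{r<1/\beta\}$. For small $\e>0$, define on $\bR^n$
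\be\label{collar}
g_\e=\frac{dr^2}{V(r)}+r^2\g_r,\qquad V=1-(1-\e^2)\frac{m(r)}{r^{n-2}},\qquad k_\e=-\e\beta\,\xi(r)\,g_\e.
\ee
Here $V\geq\e^2$, with equality on $[\frac12,2]$. The data are Euclidean near the origin and time-symmetric Schwarzschild for large $r$.

We first check the dominant energy condition. Outside $[\frac12,2]$ we have $k_\e=0$ and
$$s_{g_\e}=d\,(1-\e^2)\,r^{-d}\,m'(r)\geq0.$$
On $[\frac12,2]$ we have $s_{g_\e}=r^{-2}s_{\g_r}+O(\e^2)$, while $k_\e$ and its covariant derivative are $O(\e)$. So $\mu>|J|$ there when $\e$ is small.

Next, the mean curvature of a coordinate sphere is $\sqrt V$ times the quantity in \eqref{mc}, hence positive. On the support of $\xi$ it equals $d\e/r$, which exceeds $|P|=d\e\beta\xi$. Thus \eqref{fol} holds, and every compact domain in $(\bR^n,g_\e,k_\e)$ is admissible.

Near $r=1$, put $t=(r-1)/\e$, so that
$$g_\e=dt^2+(1+\e t)^2\g_0,\qquad k_\e=-\e\beta g_\e.$$
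Let $w=\frac12x_1$, where $x_1$ is a linear coordinate function on $S^d\subset\bR^n$. Let $\Omega_\e$ be the ball bounded by the graph $t=\e w$. Its boundary data are
$$\g=\g_0+O(\e^2),\qquad H=\e(d-\Delta_{\g_0}w)+O(\e^2),\qquad P=-\e\beta d,\qquad \om=0,$$
with errors in every $C^m$ norm. In particular
\be\label{h0}
\theta_+/\e\to h_0=(1-\beta)d-\Delta_{\g_0}w\qquad\text{as }\e\to0.
\ee

Suppose for the moment that $\g_0=\g_{+1}$. Then $L^0_+=-\Delta+\frac12d(d-1)$, and $x_1$ is an eigenfunction of $-\Delta$ with eigenvalue $d$. Hence
$$d-\Delta w=\Big(1+\frac{x_1}2\Big)d>0,\qquad v=(L^0_+)^{-1}h_0=\frac1{4(d-1)}+\frac{x_1}{d+1}.$$
Since $4(d-1)>d+1$ for $d\geq2$, the function $v$ takes both signs. Both properties persist for $\g_0$ smoothly close to $\g_{+1}$. Metrics without Killing fields are dense \cite{Eb}, so we may fix such a $\g_0$ with no non-zero Killing field. The pair $(\g_0,0)$ is strictly stable, since $s_{\g_0}>0$. By Theorem \ref{obstruction}, the data of $\partial\Omega_\e$ lie in $\cO'$ for small $\e$. They also have positive curvature and $H>0$.

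Fix such an $\e$. All sufficiently $C^\infty$-close data have these three properties as well. They are induced on $\partial\Omega_\e$ by $C^\infty$-small perturbations of $(g_\e,k_\e)$ supported in $\{\frac12<r<2\}$: one prescribes the 1-jet of $g$ and the value of $k$ along $\partial\Omega_\e$ and uses a fixed cutoff. Such perturbations preserve the strict inequalities $\mu>|J|$ and \eqref{fol} in that region, so the ball remains admissible. This proves (i). Statement (ii) follows from Lemma \ref{noext}, and (iii) from the definition of $\cO'$.
\end{proof}

\begin{remark}\label{cap}
The set where $H\leq|P|$ can be confined to any given cap in $S^d$. Choose a small function $w$ with $-\Delta_{\g_{+1}}w>0$ outside the cap. For $\g_0=\g_{+1}$ and $\beta=1$, the function $v$ determined by \eqref{h0} is non-zero and has mean zero, so it takes both signs. This persists for $\beta<1$ close to $1$ and $\g_0$ close to $\g_{+1}$. The proof then goes through unchanged, and gives $\theta_->0$ everywhere and $\theta_+>0$ outside the cap.
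\end{remark}

In \eqref{collar} the term $W$ of \eqref{var} comes from matter. In vacuum it must come from shear, which we supply using Bartnik's quasi-spherical metrics \cite{B2}.

\begin{proof}[Proof of Theorem \ref{vacuum}]
For $0<\e\leq1$ and a smooth function $0\leq\zeta(r)\leq1$, consider the axi-symmetric metric
\be\label{qs}
g=u^2dr^2+r^2\Big(d\vt^2+\sin^2\vt\,\Big(d\varphi+\frac{2\zeta(r)\cos\vt}{\e r}\,dr\Big)^2\Big),\qquad u=u(r,\vt)>0.
\ee
The coordinate spheres are round, and their second fundamental form $A$ satisfies
$$H=\frac2{ru}>0,\qquad |A|^2=\frac{2B}{r^2u^2},\qquad\text{where } B=1+\e^{-2}\zeta^2\sin^4\vt.$$
Substitute these into the identity $s_g=s_\g-|A|^2-H^2-2u^{-1}(\partial_rH+\Delta_\g u)$. One finds that $s_g=0$ if and only if
\be\label{par}
2r\,\partial_ru=u^2\Delta u-u^3+Bu,
\ee
where $\Delta$ is now the Laplacian of the unit sphere.

Take $\zeta=0$ and $u=1$ for $r\leq1$, so that $g$ is Euclidean there. The maximum principle gives $1\leq u^2\leq1+\e^{-2}$. Hence \eqref{par} is uniformly parabolic in the time variable $\log r$. Its solution exists for all $r$ and is axi-symmetric. For fixed $\e$, standard parabolic estimates bound all its derivatives in $(\log r,S^2)$, provided $\zeta$ is eventually constant.

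Suppose first that $\zeta$ is non-decreasing, with $\zeta=1$ for $r\geq2$. Then $r\partial_ru$ vanishes initially and satisfies a linear parabolic equation with non-negative source. So $u$ is non-decreasing in $r$. As $R\to\infty$, the functions $\e u(Rr,\cdot)$ therefore converge smoothly on $[\frac12,2]\times S^2$ to a function $y_\e$ on $S^2$. By \eqref{par},
\be\label{y}
-\Delta y_\e+y_\e=\frac{\e^2+\sin^4\vt}{y_\e},\qquad 0<y_\e\leq\sqrt2.
\ee
The maximum principle gives $y_\e\geq(1-\Delta)^{-1}(\sin^4\vt/\sqrt2)$, which is a positive lower bound independent of $\e$. By elliptic estimates for \eqref{y}, there is a sequence $\e_j\to0$ along which $y_{\e_j}$ converges smoothly to a positive function $y$.

Let $u_j$ be the solution for $\e=\e_j$. Choose $R_j\geq4$ so large that $\e_ju_j(R_jr,\cdot)-y_{\e_j}$ has $C^j$ norm at most $1/j$ on $[\frac12,2]\times S^2$. Now alter $\zeta$ on $r>2R_j$ so that it vanishes for $r\geq3R_j$, and solve \eqref{par} again. The solution is unchanged for $r\leq2R_j$. For $r\geq3R_j$ we have $B=1$, and in this case every positive solution of \eqref{par} gives an AF metric, by \cite{B2} or \cite[\S 2]{ST}. Let $g_j$ be the resulting metric \eqref{qs}, multiplied by $R_j^{-2}$. Each $g_j$ is a complete, scalar-flat AF metric on $\bR^3$. It satisfies \eqref{fol} with $k=0$, so it has no compact minimal surfaces and no closed embedded surfaces with $H<0$ for the outward normal.

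In the coordinate $t$ defined by $r=R_je^{\e_jt}$, the metrics $g_j$ converge smoothly on $|t|\leq1$ to
$$g_\infty=y^2dt^2+d\vt^2+\sin^2\vt\,(d\varphi+2\cos\vt\,dt)^2.$$
This metric is scalar-flat. The sphere $\{t=0\}$ is minimal in it, with
$$W=\tfrac12|A|^2=y^{-2}\sin^4\vt\not\equiv0.$$
By Theorem \ref{threshold}, for large $j$ there is a graph over this sphere whose data in $(\bR^3,g_j)$ lie in $\cO$. It bounds a ball, and Lemma \ref{noext} completes the proof.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{constraints}. Equations \eqref{E1} and \eqref{E2} are instances of the general variation formula for the expansions \cite{AMS}, which was applied to Killing fields in \cite{CM}. We derive all four equations directly, since the signs matter in \S 2.

Our conventions are $R(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]}$ and $\Rm(U,V,U',V')=\la R(U,V)U',V'\ra$. The Ricci tensor is the trace of $\Rm$ on its first and last arguments. Let $D$ be the connection of $\g$, let $e_i$ be an orthonormal frame of $T\Si$, and let $Y,Z$ be tangent to $\Si$. Repeated indices are summed, and vectors and 1-forms are identified by $\g$. The inverse space-time metric is $e_i\otimes e_i+\frac12(\ell_+\otimes\ell_-+\ell_-\otimes\ell_+)$, and
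\be\label{frame}
\nabla_Y\ell_\pm=\chi_\pm Y\pm\om(Y)\ell_\pm,\qquad \nabla_YZ=D_YZ-\tfrac12\chi_+(Y,Z)\ell_--\tfrac12\chi_-(Y,Z)\ell_+.
\ee
The Gauss, Codazzi and Ricci equations follow from \eqref{frame}. In the form needed here, they are
\begin{align}
\Rm(e_i,e_j,e_j,e_i)&=s_\g-\theta_+\theta_-+\la\chi_+,\chi_-\ra=:S,\label{gauss}\\
\Rm(e_i,Y,\ell_\pm,e_i)&=\big(\dv\chi_\pm-d\theta_\pm\pm\theta_\pm\om\mp\chi_\pm\om\big)(Y)=:C_\pm(Y),\label{codazzi}\\
\Rm(Y,Z,\ell_+,\ell_-)&=2d\om(Y,Z)+\la\chi_+Y,\chi_-Z\ra-\la\chi_-Y,\chi_+Z\ra.\label{ricci}
\end{align}
The vanishing of $\Ric(\ell_+,\ell_+)$, $\Ric(e_i,e_i)$ and $\Ric(Y,\ell_\pm)$ gives, respectively,
\be\label{vac}
\Rm(e_i,\ell_+,\ell_+,e_i)=0,\qquad \Rm(e_i,\ell_-,\ell_+,e_i)=-S,\qquad \Rm(Y,\ell_\pm,\ell_+,\ell_-)=\pm2C_\pm(Y).
\ee

Let $F(U,V)=\la\nabla_UT,V\ra$. Since $T$ is Killing, $F$ is skew and
\be\label{kill}
(\nabla_YF)(U,V)=\Rm(Y,T,U,V).
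\ee
By definition $F(\ell_+,\ell_-)=2\ka$. Differentiating \eqref{T} with the help of \eqref{frame} gives
$$F(Y,Z)=(a\chi_+-b\chi_-)(Y,Z)+\la D_YX,Z\ra.$$
The vanishing of the symmetric part is \eqref{E0}. The same differentiation shows that the 1-forms $\alpha_\pm=F(\cdot,\ell_\pm)$ on $\Si$ are
\be\label{alpha}
\alpha_+=-2(db-b\om)-\chi_+X,\qquad \alpha_-=2(da+a\om)-\chi_-X.
\ee

We compute $\dv\alpha_+-\la\om,\alpha_+\ra$ in two ways. First use \eqref{frame} and \eqref{kill}, noting that $F(e_i,\chi_+e_i)=0$, and then \eqref{codazzi} and \eqref{vac}. This gives
$$\dv\alpha_+-\la\om,\alpha_+\ra=\ka\theta_+-\Rm(e_i,T,\ell_+,e_i)=\ka\theta_+-bS-C_+(X).$$
On the other hand, \eqref{alpha} gives
$$\dv\alpha_+-\la\om,\alpha_+\ra=2L_+b-s_\g b-(\dv\chi_+)(X)+\chi_+(\om,X)-\la\chi_+,DX\ra,$$
and $-\la\chi_+,DX\ra=a|\chi_+|^2-b\la\chi_+,\chi_-\ra$ by \eqref{E0}. When the two expressions are equated, the terms $s_\g b$, $b\la\chi_+,\chi_-\ra$, $(\dv\chi_+)(X)$ and $\chi_+(\om,X)$ cancel. What remains is \eqref{E1}.

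Replacing $(e_0,T)$ by $(-e_0,-T)$ interchanges $\ell_+$ with $\ell_-$ and $a$ with $b$. It changes the signs of $X$ and $\om$, and leaves $\ka$ fixed. This turns \eqref{E1} into \eqref{E2}.

Finally, differentiate $2\ka=F(\ell_+,\ell_-)$ along $Y$. By \eqref{frame} and \eqref{kill},
$$2Y(\ka)=\Rm(Y,T,\ell_+,\ell_-)+\alpha_-(\chi_+Y)-\alpha_+(\chi_-Y).$$
Insert \eqref{ricci}, \eqref{vac} and \eqref{alpha}. The terms quadratic in $\chi_\pm$ cancel, leaving
$$d\ka=aC_++bC_-+\chi_+(da+a\om)+\chi_-(db-b\om)-\iota_Xd\om.$$
By the definition of $C_\pm$ in \eqref{codazzi}, this is \eqref{E3}. \qed

\end{document}
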